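# Schwarz's problem and the monodromy of rigid local systems in large rank

Claude

*Autonomous unpublished manuscript*

**Abstract.** We classify the irreducible rigid local systems with finite monodromy on the punctured Riemann sphere, in all ranks above an absolute constant. They form three explicit families. No restriction is placed on the number of punctures or on the local monodromy. We also determine the monodromy groups of all primitive rigid local systems of large rank. Both results extend to local systems with any fixed number of accessory parameters.

## 1. Introduction

A local system $V$ of rank $n$ on the complement of a finite subset of $\mathbb P^1$ is a tuple $g_1,\dots,g_s\in GL_n(\mathbb C)$ with product $1$, up to conjugacy. If $V$ is irreducible, its number of *accessory parameters* is
$$a(V)=\sum_i\dim(\text{conjugacy class of }g_i)-2(n^2-1),$$
and $V$ is *rigid* exactly when $a(V)=0$ [Ka, Theorem 1.1.2]. Two classical problems are to find the rigid systems with finite monodromy, that is, the rigid Fuchsian equations with algebraic solutions, and to determine the monodromy groups of rigid systems in general.

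### Previous results

Schwarz [Sc] solved the finiteness problem in rank two. Beukers and Heckman [BH] solved both problems for hypergeometric systems. Haraoka [Ha] solved the finiteness problem for Pochhammer systems, and Radchenko and Rodriguez Villegas [RV] studied a family of rank four. Dettweiler and Reiter [DR] found rigid systems with group $G_2$.

The strongest general results on finite monodromy are Belkale's [Be]. He proved that a unitary rigid system with $s$ punctures and all $g_i^M=1$ has rank at most a constant $C(s,M)$. He parametrized these systems by certain vertices of a polytope, and showed that finite monodromy forces rank one when $M$ is prime. Negami [Ne] determines when a middle convolution of one fixed finite system is finite. I know of no earlier classification that does not fix the rank, the family, or the local orders.

### The three families

Two systems are *equivalent* if they differ by a Möbius transformation and a twist by a system of rank one. The families below consist of irreducible systems and are taken up to equivalence.

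**I. Hypergeometric systems.** These are singular only at $0$, $\infty$ and one further point $x$, where $g_x-1$ has rank one.

**II. Folded hypergeometric systems.** These are the irreducible summands of $\rho_*H$, where $\rho(z)=z+1/z$ and $H$ is hypergeometric with $g_0$ conjugate to $g_\infty$.

**III. Elliptic systems.** Let $E=\mathbb C/\Lambda$ be an elliptic curve with an action of the group $\mu_e$ of $e$th roots of unity, where $e\in\{2,3,4,6\}$. The quotient $\pi:E\to\mathbb P^1$ has ramification indices $(e_x)=(2,2,2,2)$, $(3,3,3)$, $(2,4,4)$ or $(2,3,6)$, with $e_x=1$ elsewhere. Call $V$ *elliptic* if every $g_x^{e_x}$ is scalar. Equivalently, $V$ is a projective representation of $\Lambda\rtimes\mu_e$.

Members of I and II are rigid. Such a system has finite monodromy exactly when the hypergeometric system defining it does, and those are listed in [BH]. An elliptic system is rigid unless it is induced from $\Lambda$, in which case $a=2$. Rigid elliptic systems have finite projective monodromy and exist in every rank (Proposition 3.2).

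### New results

Fix an integer $A\ge0$. The case $A=0$ is that of rigid systems.

**Theorem A.** *There is $n_0=n_0(A)$ such that every irreducible $V$ with $a(V)\le A$, rank greater than $n_0$, and finite monodromy belongs to family I, II or III. The same holds for virtually solvable monodromy.*

We use three more terms. An irreducible $V$ of rank $n$ is:

- *primitive* if it is not a direct image under a cover of degree greater than one;
- *classical* if the Zariski closure of its projective monodromy has Lie algebra $\mathfrak{sl}_n$, $\mathfrak{sp}_n$ or $\mathfrak{so}_n$;
- *standard* if it is equivalent to the $n$-dimensional reflection representation of $S_{n+1}$, with local monodromies a transposition, an $(n+1)$-cycle, and a permutation with exactly two cycles, of coprime lengths.

Standard systems are hypergeometric.

**Theorem B.** *A primitive $V$ with $a(V)\le A$ and sufficiently large rank is standard, or elliptic, or of the form $V_1\otimes V_2$, where $V_1$ is classical and $V_2$ has rank at most $6$ and projective monodromy $1$, $A_4$, $S_4$ or $A_5$.*

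In particular, a rigid system of large rank that stays irreducible on all finite covers is classical.

**Theorem C.** *Fix also $B$. An irreducible $V$ with $a(V)\le A$ and sufficiently large rank either belongs to I, II or III, or equals $f_*(V_1\otimes V_2)$, where $f$ is a rational function, $V_1,V_2$ are as in Theorem B, and $\operatorname{rk}V_1>B$.*

Theorem C implies Theorem A.

**Corollary D.** *Consider irreducible systems with finite monodromy and $a(V)\le A$, and take $n_0(A)$ large enough.*

1. *Apart from standard and elliptic ones, there are only finitely many primitive tuples without scalar entries, up to conjugacy and scalars.*
2. *The number of non-scalar local monodromies is bounded in terms of $A$. It is at most four if $n>n_0$.*
3. *If $a(V)>2$, then $n\le n_0$.*
4. *If all $g_i^M=1$, then $n\le\max(n_0,M)$.*

For finite monodromy, part 4 replaces Belkale's $C(s,M)$ by a bound that is linear in $M$ and independent of $s$. Linear growth is optimal: the hypergeometric system with $g_0^n=1$ and $g_\infty^n=-1$ has finite monodromy and $M=2n$.

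The proof does not give a numerical value of $n_0$, and I do not list the exceptions of small rank.

### Results used

Besides textbook representation theory and the classification of finite simple groups, we use the following.

**(F1)** Let $\xi$ be a nontrivial irreducible character of a finite quasisimple group of Lie type over $\mathbb F_q$, and let $h$ be noncentral. Then $|\xi(h)|/\xi(1)$ is bounded away from $1$ by an absolute constant, and tends to $0$ uniformly as $q\to\infty$ [Gl]. For classical groups it also tends to $0$ uniformly as the *support* of $h$ tends to infinity [LST, Theorem 1.2.1]. The support is the codimension of the largest eigenspace on the natural module.

**(F2)** There are $b>0$ and $\beta<1$ such that the normalized character of the Specht module $S^\lambda$ of $S_m$, at a permutation moving $j$ points, has absolute value at most $\max(\beta,\lambda_1/m,\lambda_1'/m)^{bj}$, for $m>4$ [Ro].

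**(F3)** The triples of partitions with nonzero Kronecker coefficient are closed under addition [CHM].

**(F4)** For a simple Lie algebra, $V_\lambda\otimes V_\lambda^*$ contains the irreducible module with extreme weight $\lambda-w\lambda$, for every Weyl group element $w$ [Ku].

The strategy is modelled on the genus zero problem for permutation groups [GT, FM, NZ]. Lemma 4.1 adapts the idea of Do–Zieve and Neftin–Zieve (see [NZ]) that a cover whose fibre square has small genus is ramified almost like a Galois cover. Lemma 2.1(a) is a case of Scott's inequality [Sco]. Elliptic systems are modules over specializations of the algebras in [EOR].

## 2. Preliminaries

Curves are smooth, projective and connected, and $\chi_Z=2-2\,\mathrm{genus}(Z)$. A local system "on $Z$" lives on the complement of a finite set, which we enlarge freely. The fundamental group is then free, so projective representations lift. All local systems below are semisimple.

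For $M$ on $Z$, put $\operatorname{dr}M=\sum_x\operatorname{rk}(g_x-1)$ and $h^i(M)=\dim H^i(Z,j_*M)$. The Euler–Poincaré formula reads
$$\chi(M):=\chi_Z\operatorname{rk}M-\operatorname{dr}M=2h^0(M)-h^1(M).\tag{1}$$
The $h^i$ are additive in direct sums and unchanged by direct image under finite covers. Put $a(V)=h^1(\operatorname{End}V)$, which agrees with the earlier definition. If the direct image of $M$ is a summand of $\operatorname{End}V$, then $\chi(M)\ge-h^1(M)\ge-a(V)$.

**Multiplicities.** For $g\in GL_n$, let $m_g(\lambda,j)$ be the number of Jordan blocks with eigenvalue $\lambda$ and size at least $j$. We identify $\mathbb C^*$ with $\mathbb C^*\times\{1\}$, so $m_g(\lambda)=\dim\ker(g-\lambda)$. The space of intertwiners between $g$ and $h$ has dimension $\langle m_g,m_h\rangle$. Put
$$p_g=m_g/n,\qquad\kappa(g)=\|p_g\|_2^2.$$
Then $p_g$ is a probability vector, and $\kappa(g)\le\max p_g$. In particular $\kappa(g)\le1-1/n$ unless $g$ is scalar.

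Write $m_x,p_x,\kappa_x$ for these invariants of $g_x$, and put $\Sigma(V)=\sum_x(1-\kappa_x)$. For irreducible $V$, (1) gives
$$\Sigma(V)=\chi_Z+\frac{a(V)-2}{n^2}.\tag{2}$$

A *coset* will mean a coset of a finite subgroup of $\mathbb C^*$. If $C\ne C'$ are cosets with $|C|\ge|C'|$, then at least half of $C$ lies outside $C'$.

**Lemma 2.1.** *Let $M$ be irreducible of rank at least $2$ on $\mathbb P^1$.*

(a) *$m_0(\lambda)+m_\infty(\lambda^{-1})\le\sum_{x\in\mathbb C^*}\operatorname{rk}(g_x-1)$ for every $\lambda$.*

(b) *$\sum_x(1-\max p_x)>1$.*

*Proof.* For (a), twist so that $\lambda=1$ and use $\chi\le0$. For (b), omit one non-scalar $g_x$. The remaining ones generate the monodromy, so their largest eigenspaces have zero intersection. ∎

**Signatures.** A *signature* on $Z$ is a family $e_x\in\{1,2,\dots,\infty\}$, almost all equal to $1$. Points with $e_x=\infty$ are *cusps*. We recall three facts about the number $\sum(1-1/e_x)-\chi_Z$.

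- If it is positive, it is at least $1/42$.
- If it is negative, the orbifold group is finite cyclic, dihedral, $A_4$, $S_4$ or $A_5$.
- If it is zero, the signature is *Euclidean* and the orbifold group is solvable.

The Euclidean signatures on $\mathbb P^1$ are the four in III, together with $(\infty,\infty)$ and $(2,2,\infty)$. The last two have groups $\mathbb Z$ and $D_\infty$, whose irreducible projective representations have dimension at most $2$.

Let $\operatorname{ord}_xU$ be the projective order of the local monodromy of $U$ at $x$. Call $U$ *non-hyperbolic* if $\sum(1-1/\operatorname{ord}_xU)\le\chi_Z$. Its projective monodromy is then solvable or $A_5$.

**Sequences.** It suffices to show that every sequence of systems with $a(V)\le A$ and $n\to\infty$ has a member satisfying the desired conclusion. From now on objects vary in such a sequence, and $O(\cdot)$ and $o(\cdot)$ refer to it. We pass to subsequences without comment.

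**Lemma 2.2.** *If $\Sigma(M)\le\chi_Z+o(1)$, and $\kappa_x(M)\le1/\operatorname{ord}_xU+o(1)$ uniformly in $x$, then $U$ is non-hyperbolic.*

*Proof.* At most four points have $\operatorname{ord}_xU>1$. Hence $\sum(1-1/\operatorname{ord}_xU)\le\chi_Z+o(1)$, and the gap $1/42$ removes the error. ∎

## 3. Nearly flat systems

Let $V$ be a system on $\mathbb P^1$. Choose a Euclidean signature and, at each non-cusp $x$, a coset $C_x$ of $\mu_{e_x}$, equal to $\{1\}$ for almost all $x$. Put
$$v_x=m_x-\frac n{e_x}1_{C_x},\qquad Q_x=\|v_x\|_2^2,\qquad Q=\sum Q_x.$$
Let $k_x$ be the total mass of $m_x$ outside $C_x$. Then
$$Q_x\ge k_x^2/e_x+k_x,\qquad\|m_x\|_2^2=Q_x+n^2/e_x-2nk_x/e_x.$$
For irreducible $V$, (2) becomes
$$2-a(V)=Q-2n\sum_x\frac{k_x}{e_x}+\sum_{x\text{ cusp}}\|m_x\|_2^2.\tag{3}$$

Suppose there are $c\ge1$ cusps. Twist so that every $C_x$ is $\mu_{e_x}$, compensating at a cusp. Place the special points at $0,\infty$ if $c=2$, and at $2,-2,\infty$ if $c=1$. Put $k=\frac2c\sum k_x/e_x$. This is the sum over $\mathbb C^*$ of $\operatorname{rk}(g_x-1)$, for $V$ if $c=2$ and for $\rho^*V$ if $c=1$. Now (3) reads
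$$2-a(V)=Q-R,\qquad R=\sum_{x\text{ cusp}}\ \sum_{\lambda,j}m_x(\lambda,j)\bigl(k-m_x(\lambda,j)\bigr).\tag{4}$$

For $n\ge3$, Lemma 2.1(a) applies to $V$ and to each irreducible summand of $\rho^*V$. So $m_x\le k$ at the cusps, whence $k\ge1$ and $R\ge0$. Note that $R=0$ if $k=1$. The lemma also gives
$$m_\infty(\lambda)+m_\infty(\lambda^{-1})\le k\qquad\text{if }c=1.\tag{5}$$

Call a sequence *nearly flat* if the choices can be made with $\sum_x\|v_x\|_1=O(1)$.

**Proposition 3.1.** *Let $V$ be irreducible and nearly flat, with $a(V)=O(1)$ and $n\to\infty$.*

(a) *If there are no cusps, $V$ is elliptic.*

(b) *If there are cusps, $k$ and $R$ are bounded. So at each cusp, all but $O(1)$ of the mass of $m_x$ lies where $m_x=k$.*

(c) *If moreover $R=0$, then $V$ belongs to I or II.*

*Proof.* Both $Q$ and $\sum k_x$ are bounded. Without cusps, (3) forces every $k_x$ to vanish, which is (a). Part (b) follows from (4).

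If $R=0$, then $Q\le2$. By the lower bound on $Q_x$, exactly one $k_x$ is nonzero, and it equals $1$. If $c=2$, this says that $V$ is hypergeometric.

Suppose $c=1$ and $e_x=2$, so $k=1$. Each irreducible summand of $H=\rho^*V$ has rank at least $n/2$, so it is singular somewhere on $\mathbb C^*$. Thus $H$ is irreducible and hypergeometric. Its monodromies at $0$ and $\infty$ are conjugate, and $V\subset\rho_*H$.

Suppose $c=1$ and $e_x=1$. Then $k=2$, $a(V)=0$ and $Q_{\pm2}=0$. Twisting by the quadratic character of $\rho$ therefore preserves the local monodromies of $V$, and by rigidity it preserves $V$. So $V=\rho_*H$ and $\rho^*V=H\oplus\iota^*H$, where $\iota(z)=1/z$. Since $k=2$, the system $H$ is hypergeometric. Finally, $m_\infty(V)=m_0(H)+m_\infty(H)$ is a sum of two $\{0,1\}$-valued functions and takes only the values $0$ and $2$. Hence $m_0(H)=m_\infty(H)$. ∎

**Proposition 3.2.** *Systems in I and II are rigid. An elliptic system has $a=2$ if it is induced from $\Lambda$. Otherwise it is rigid with finite projective monodromy, and this case occurs in every rank.*

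*Proof.* In family I we have $R=0$ and $Q=2$. In family II, suppose first that the third singular point of $H$ is not $\pm1$. Then $\rho_*H$ is irreducible, and again $R=0$ and $Q=2$. If that point is $\pm1$, then $\iota^*H\cong H$ by rigidity. So $\rho^*V=H$, and $a(V)\le a(H)=0$.

Let $V$ be elliptic. Since $\mu_e$ is cyclic, $V|_\Lambda$ is a sum of distinct irreducible projective representations, permuted transitively by $\mu_e$. Let $\Theta$ be one of them, and let $\mu'$ be their common stabilizer. Nontrivial characters of $\Lambda$ have no cohomology on $E$, so
$$a(V)=\dim\bigl(H^1(E,\mathbb C)\otimes\mathbb C[\mu_e/\mu']\bigr)^{\mu_e}=\dim H^1(E,\mathbb C)^{\mu'}.$$
This is $2$ if $\mu'=1$, and $0$ otherwise.

The characters in $\operatorname{End}\Theta$ are distinct and form a finite group $F$. Each summand of $V|_\Lambda$ is $\Theta\otimes\psi$ for a character $\psi$, unique modulo $F$. If $1\ne\zeta\in\mu'$, then $\zeta(\psi)/\psi\in F$, so $\psi$ has finite order. Hence $\operatorname{End}V$ has finite monodromy.

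For existence, let $E[n]\rtimes\mu_e$ act projectively on the theta functions $H^0(E,\mathcal O(n\cdot0))$. The subgroup $E[n]\cong\Lambda/n\Lambda$ acts irreducibly. ∎

For elliptic systems, (3) gives $Q\le2$, so all eigenvalue multiplicities are within $\sqrt2$ of $n/e_x$. This answers negatively the question in [Be] of whether a unitary rigid system must have a local eigenvalue of multiplicity one.

## 4. Direct images

Let $f:X\to\mathbb P^1$ have degree $d$, and let $L$ have rank $r$ on $X$. Write $i_y$ for the ramification index at $y$, and put $N_x=|f^{-1}(x)|$. Define
$$u_y(\lambda,j)=p_y(\lambda^{i_y},j),$$
where $p_y$ refers to $L$. Then $0\le u_y\le1$, the total mass of $u_y$ is $i_y$, and $m_x(f_*L)=r\sum_{f(y)=x}u_y$.

For $y,y'$ in the fibre over $x$, put
$$b(y,y')=i_{y'}-\langle u_y,u_{y'}\rangle\ge0,\qquad\Delta_x=\sum_{y,y'}b(y,y')=dN_x-\Bigl\|\sum_yu_y\Bigr\|_2^2.$$
The Riemann–Hurwitz formula $\sum_x(d-N_x)=2d-\chi_X$ gives
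$$\sum_x\Delta_x=d\chi_X-r^{-2}\chi(\operatorname{End}f_*L).\tag{6}$$

**Lemma 4.1.** *Suppose $r$ is bounded, $d\to\infty$, and $h^1(\operatorname{End}f_*L)=O(1)$. Then $\chi_X\ge0$ and $f_*L$ is nearly flat. If $L$ is trivial, one may take $C_x=\mu_{e_x}$.*

*Proof.* By (6), $\chi_X\ge0$ and $\sum\Delta_x=O(d)$.

Each $u_{y'}$ is a convex combination of indicator functions of sets $C\times\{j\}$, with $C$ a coset of $\mu_{i_{y'}}$. The quantity $b(y,y')+b(y',y)$ is the corresponding average of $\|u_y-1_{C\times\{j\}}\|_1$. That norm is smallest for $j=1$. Averaging also over $y'$, we find a coset $C_x$ with
$$\epsilon_x:=\sum_{f(y)=x}\|u_y-1_{C_x}\|_1\le2\Delta_x/N_x.$$
If $L$ is trivial, $C_x$ is a subgroup.

At most eight points have $N_x\le3d/4$, and we may assume that their ratios $N_x/d$ converge. Declare those with limit $0$ to be cusps. At all other points put $e_x=|C_x|$.

The sum of $\epsilon_x$ over non-cusps is $O(1)$, and $|d-N_xe_x|\le\epsilon_x$. So the finite $e_x$ are bounded, and $e_x=1$ outside the eight points. Riemann–Hurwitz gives $\sum(1-1/e_x)=2+o(1)$, so the signature is Euclidean. Finally, $\|v_x\|_1\le2r\epsilon_x$. ∎

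Whenever there are cusps, $N$ denotes the number of points of $X$ above them. We will use the following observation twice.

$(*)$ If $i_y$ divides $e_{f(y)}$ for all $y$ above non-cusps, then all points above cusps have the same index, which is $d$ or $d/2$.

Indeed, the monodromy group of $f$ is then a quotient of $\mathbb Z$ or $D_\infty$. A loop around a cusp generates a normal subgroup of index at most two.

**Proposition 4.2.** *If $V=f_*L$ is irreducible, $a(V)\le A$, $r$ is bounded and $d\to\infty$, then $V$ belongs to I, II or III.*

*Proof.* By Lemma 4.1 and Proposition 3.1, we may assume that there are cusps, and we must show $R=0$. Normalize as in Section 3, and put $\sigma_y=1-\max p_y$. For $y$ above a non-cusp $x$, put
$$\theta_y=\frac{i_y}{e_x},\qquad t_y=\theta_y-\frac1{e_x}\sum_{\lambda\in\mu_{e_x}}u_y(\lambda).$$
Then $t_y\ge0$ and $t_y\ge\theta_y-1+\sigma_y$. Also $T:=\sum t_y=ck/(2r)>0$.

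Riemann–Hurwitz says that $\sum(\theta_y-1)=N-\chi_X$. Therefore
$$T\ge N-\chi_X+\sum_{y\text{ above non-cusps}}\sigma_y.\tag{7}$$
At each cusp, $m_x$ attains the value $k$, so $k\le r\sum_{f(y)=x}(1-\sigma_y)$. Summing over the cusps gives
$$2T\le N-\sum_{y\text{ above cusps}}\sigma_y.$$
Together these inequalities yield $T+\sum_y\sigma_y\le\chi_X$. In particular $X=\mathbb P^1$.

*Suppose $r\ge2$.* Lemma 2.1(b) gives $T<1$. If $i_y\nmid e_x$, then $t_y\ge(i_y-\gcd(i_y,e_x))/e_x\ge1$, because $e_x\le2$. So $(*)$ applies. At each cusp, $m_x$ is therefore invariant under $\mu_i$ for some $i\ge d/2$. Then $i$ divides the bounded number $R$, and $R=0$.

*Suppose $r=1$.* Each $u_y$ is the indicator function of a coset. We have $N_x\ge k$ at each cusp, and we may assume $k\ge2$.

If $N_x=k$ at every cusp, Proposition 3.1(b) shows that the $k$ cosets over $x$ agree up to $O(1)$ elements. They are large, so they coincide, and $R=0$.

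Otherwise (7) gives $ck+1\le N\le ck/2+2$. This forces $c=1$, $k=2$, $N=3$, and equality in (7). Equality means that $u_y=1$ on $\mu_{e_x}$, so $e_x$ divides $i_y$, for every $y$ above a non-cusp $x$. Thus $(f-2)/(f+2)$ is a square, and $f=\rho\circ h$.

The function $h$ has three distinct zeros and poles in all. So the three cosets $C_1,C_2,C_3$ above $\infty$ satisfy $|C_1|+|C_2|=|C_3|=d/2$. All but $O(1)$ elements of $C_3$ lie in $C_1\cup C_2$. Each of $|C_3\cap C_1|$ and $|C_3\cap C_2|$ is zero or a proper divisor of $d/2$, so both equal $d/4$. Hence $|C_1|=|C_2|=d/4$. Now $d/4$ divides $R$, and again $R=0$. ∎

**Proposition 4.3.** *Let $f$ have monodromy group $A_d$ or $S_d$, with $d\to\infty$, and write $f_*\mathbb C=\mathbb C\oplus W$. If $a(W)=O(1)$, then $f$ has exactly three branch points, with the cycle types of a standard system.*

*Proof.* Since $W$ is a summand of $\operatorname{End}W$, we have $h^1(\operatorname{End}f_*\mathbb C)\le3a(W)$. By Lemma 4.1, $f_*\mathbb C$ is nearly flat with $C_x=\mu_{e_x}$, and hence so is $W$. There are cusps, because the monodromy is not solvable.

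If $c=1$, then (5) and the symmetry $m_\infty(\lambda)=m_\infty(\lambda^{-1})$ give $m_\infty\le k/2$. This contradicts Proposition 3.1(b). So $c=2$.

Riemann–Hurwitz gives $N=k+\chi_X$, while $N\ge2k$. Thus $\chi_X=2$ and $k\le2$. If $k=2$, then $N_0=N_\infty=2$, and both cusps have cycle type $(d/2,d/2)$, as in the preceding proof. This violates Lemma 2.1(a).

So $k=1$ and $N=3$. The local monodromies are a transposition, a $d$-cycle, and a permutation with two cycles. The two lengths are coprime because $m_x\le1$. ∎

**Proposition 4.4.** *Let $V=f_*L$ be irreducible with $a(V)\le A$, where $X=\mathbb P^1$, $r\to\infty$, and $d\ge2$ is arbitrary.*

(a) *If $L$ is standard, then $V$ belongs to I.*

(b) *If $L$ is elliptic, then $V$ is elliptic.*

*Proof.* (a) Let $Y=\{y_0,y_\infty\}$ be the two points where $L$ has simple spectrum, and let $y_1$ be the point of the transposition. For $y\in Y$ we have $u_y\le1/r$, so $\sum_{y'}b(y,y')\ge d(1-1/r)$. By (6),
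$$\sum_{y\notin Y}\sum_{y'}b(y,y')=o(d).\tag{8}$$

For $y\notin Y$ there is a coset $C_y$ of $\mu_{i_y}$ with $|u_y-1_{C_y}|\le1/r$ pointwise. If $C_y\ne C_{y'}$ and $i_{y'}\ge i_y$, then
$$b(y,y')\ge(1-1/r)^2\,i_{y'}/2\ge(i_y+i_{y'})/5.$$
A fibre disjoint from $Y$ whose cosets are not all equal would thus contribute at least $d/5$ to (8). So for $x\notin f(Y)$ the cosets all equal one coset $C_x$. Put $e_x=|C_x|$, and declare the points of $f(Y)$ to be cusps. Riemann–Hurwitz gives
$$N-2=d\Bigl(\sum_x(1-1/e_x)-2\Bigr).$$

If $N>2$, then $N-2\ge d/42$. Each $y\notin Y$ above a cusp shares its fibre with some $y'\in Y$, and $b(y,y')\ge1-i_y/r$. These terms total at least $d/42-2d/r$, contradicting (8). Hence $N=2$ and the signature is Euclidean.

Now $v_x=0$ except at $x=f(y_1)$, where $k_x=e_x$ and $\|v_x\|_1=2e_x$. So $V$ is nearly flat, with $k=2/c$. If $c=2$, then $k=1$ and $V$ is hypergeometric.

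If $c=1$, then $(*)$ and the boundedness of $R$ show that the spectra of $L$ at $y_0$ and $y_\infty$ agree up to $O(1)$ elements. One spectrum lies in a coset of $\mu_{r+1}$. The other lies in two cosets of orders prime to $r+1$. They share at most two elements, a contradiction.

(b) Let $(\varepsilon_y)$ be the signature of $L$. Let $D$ be a non-diagonal component of the normalized fibre square of $f$, with projections $f_1,f_2$ to $X$. The direct image of $\operatorname{Hom}(f_1^*L,f_2^*L)$ is a summand of $\operatorname{End}V$. Hence
$$\chi_D-\sum_{z\in D}\bigl(1-\langle p_z(f_1^*L),p_z(f_2^*L)\rangle\bigr)\ge-A/r^2.\tag{9}$$

At a point $z$, for $l=1,2$, let $j_l$ be the ramification index of $f_l$, and put $\varepsilon_l=\varepsilon_{f_l(z)}$. Since $Q\le2$ for $L$, the vector $p_z(f_l^*L)$ is supported on a coset $C_l$ of size $\varepsilon_l/\gcd(\varepsilon_l,j_l)$, and is uniform on it up to $O(1/r)$.

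Every nonzero term of the sum in (9) is thus at least $1/2-o(1)$, so there are at most four. The inner product at $z$ is $\alpha_z+O(1/r)$, where
$$\alpha_z=\frac{|C_1\cap C_2|}{|C_1||C_2|}\in\tfrac1{144}\mathbb Z.$$
It follows that $\chi_D\ge\sum_z(1-\alpha_z)$.

On the other hand, $\alpha_z\le1/|C_l|\le j_l/\varepsilon_l$, and Riemann–Hurwitz for $f_l$ gives $\chi_D=\sum_z(1-j_l/\varepsilon_l)$. So equality holds throughout. At every $z$ we get $C_1=C_2$ and $j_l|C_l|=\varepsilon_l$.

Given $y\ne y'$ over $x$, apply this to a point $z$ above $(y,y')$. Since $i_yj_1=i_{y'}j_2$, the number $e_x:=i_y\varepsilon_y$ does not depend on $y$. Since $C_1=C_2$, neither does the scalar $g_y^{\varepsilon_y}$. Thus $g_x^{e_x}$ is scalar on $V$. By Riemann–Hurwitz, $(e_x)$ is Euclidean. ∎

## 5. Tensor products

**Lemma 5.1.** *Let $g\in GL_{n_1}$ and $h\in GL_{n_2}$. Then $\kappa(g\otimes h)\le\kappa(g)$. If the difference is $o(1/n_2)$, then $\kappa(g)\le1/\operatorname{ord}h+o(1)$, where $\operatorname{ord}$ is the projective order.*

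*Proof.* Let $J$ run over the Jordan blocks of $h$. The vector $p_{g\otimes h}$ is the average of the $p_{g\otimes J}$ with weights $|J|/n_2$. So
$$\kappa(g)-\kappa(g\otimes h)=\sum_J\frac{|J|}{n_2}\Bigl(\kappa(g)-\kappa(g\otimes J)+\|p_{g\otimes J}-p_{g\otimes h}\|_2^2\Bigr).$$
We have $\kappa(g\otimes J)=\langle p_{\operatorname{Ad}g},p_{\operatorname{Ad}J}\rangle$, and $\operatorname{Ad}J$ is unipotent with $|J|$ blocks. Therefore
$$\kappa(g)-\kappa(g\otimes J)\ge(1-1/|J|)\,\beta,\qquad\beta=p_{\operatorname{Ad}g}(1,1)-p_{\operatorname{Ad}g}(1,2)\ge0.$$
This proves the first assertion. Now assume that the difference is $o(1/n_2)$.

If some $|J|\ge2$, then $\beta=o(1)$. By the Clebsch–Gordan rule, $n_1^2\beta$ is the sum of the squared multiplicities of the distinct Jordan blocks of $g$. Each multiplicity is therefore $o(n_1)$. There are at most $n_1/D$ blocks of size at least $D$, for any $D$. Hence $\max p_g=o(1)$.

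If $h$ is semisimple, the first display shows that $p_g$ is invariant up to $o(1)$ under translation by any ratio of eigenvalues of $h$. These ratios generate a group of order $\operatorname{ord}h$. For fixed $D$, products of at most $D$ ratios give at least $\min(D,\operatorname{ord}h)$ distinct elements. So $\max p_g\le1/\min(D,\operatorname{ord}h)+o(1)$, for every $D$. ∎

**Proposition 5.2.** *Let $U_1,U_2$ be systems on a curve $Z$, of ranks $n_1\ge n_2$, with $U_1$ irreducible and $n_1\to\infty$. If $\Sigma(U_1\otimes U_2)\le\chi_Z+o(1/n_2)$, then $U_2$ is non-hyperbolic.*

*Proof.* By (2), $\Sigma(U_1)\ge\chi_Z-2/n_1^2$. So the nonnegative numbers $\kappa_x(U_1)-\kappa_x(U_1\otimes U_2)$ have sum $o(1/n_2)$. Apply Lemmas 5.1 and 2.2. ∎

We also need to compute fixed spaces from characters. Let $G$ be a reductive group, possibly disconnected. For a representation $M$, put $\tau_M=\operatorname{tr}_M/\dim M$. Call an element *compact* if it lies in a compact subgroup.

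Let $g=g_{ss}g_u$ be a Jordan decomposition in $G$. Choose a Jacobson–Morozov homomorphism $\eta:SL_2\to C_G(g_{ss})$ for $g_u$. Let $t$ be Haar distributed in the maximal compact subgroup of the Zariski closure of $\langle g_{ss}\rangle$. Let $\theta$ be an independent angle with density $(1+\cos\theta)/2\pi$. Denote by $\nu_g$ the law of the compact element $t\,\eta(\operatorname{diag}(e^{i\theta},e^{-i\theta}))$.

The number of irreducible summands of an $SL_2$-module is the sum of the multiplicities of its weights $0$ and $1$. Hence
$$\frac{\dim M^g}{\dim M}=\int\tau_M\,d\nu_g.\tag{10}$$
The image of $\nu_g$ in $G/G^0$ is uniform on the powers of $g$. If $e$ divides the order of $g$ in $G/G^0$, then the part of $\nu_g$ on the components $g^{ej}G^0$ is $\frac1e\nu_{g^e}$.

**Lemma 5.3.** *Suppose a system on $Z$ has monodromy dense in $G$, and $G'\subset G$ is a closed subgroup of index two, defining a double cover $Z'$. Let $\delta\to0$, and let $M$ be a representation of $G$ with $\tau_M=O(\delta)$ on the compact elements outside $G'$. If $\chi(M)\ge-O(\delta)\operatorname{rk}M$ on $Z$, then the same holds on $Z'$.*

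*Proof.* At a branch point, (10) gives $2\dim M^g=\dim M^{g^2}+O(\delta)\operatorname{rk}M$. So there are at most four branch points. Riemann–Hurwitz then gives $\chi(M|_{Z'})=2\chi(M)+O(\delta)\operatorname{rk}M$. ∎

## 6. Basic systems

Let $G\subset PGL(V)$ be the Zariski closure of the projective monodromy of an irreducible system $V$ on $\mathbb P^1$. It is reductive. Call $V$ *basic* if some minimal nontrivial closed normal subgroup $N$ of $G$ acts irreducibly.

**Proposition 6.1.** *A basic $V$ with $a(V)\le A$ and $n\to\infty$ is standard, elliptic or classical.*

Either $N$ is finite abelian, or $N=S^\ell$, where $S$ is a nonabelian finite simple group or a simple adjoint algebraic group. In the second case $N$ has trivial centralizer, $V=W_1\otimes\dots\otimes W_\ell$, and $G$ permutes the factors transitively. Put $w=\dim W_i$.

Write $\phi=\tau_{\operatorname{End}V}$. For a compact element $g$ with unitary lift $\tilde g$, we have $\phi(g)=|\operatorname{tr}\tilde g|^2/n^2$.

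When the number $s$ of non-scalar local monodromies is bounded, we take it to be constant. We then view all the systems as projective representations of $\Gamma=\langle\gamma_1,\dots,\gamma_s\mid\prod\gamma_i=1\rangle$, with $\gamma_i\mapsto g_i\in G$.

**Lemma 6.2.** *Let $K\lhd\Gamma$ have infinite index, and let $e_i$ be the order of $\gamma_i$ in $\Gamma/K$. Suppose that $\kappa(g_i)\le1/e_i+o(1)$. Suppose also that, for finite $e_i$, the limit $\kappa(g_i)\to1/e_i$ forces $g_i^{e_i}=1$. Then $V$ is elliptic.*

*Proof.* As $\Gamma/K$ is infinite, $\sum(1-1/e_i)\ge2$. As $\Sigma(V)\to2$, equality holds and $\kappa(g_i)\to1/e_i$. So $V$ is a projective representation of a Euclidean orbifold group. There are no cusps, because $n>2$. ∎

We now prove Proposition 6.1 in six cases. They are exhaustive by the classification of finite simple groups, since a finite $N$ has order at least $n^2$.

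### Case 1: $\ell\ge2$ and $w\to\infty$

Let $Z$ and $Z'$ be the covers defined by the stabilizers of the unordered pair $\{1,2\}$ and the ordered pair $(1,2)$. On $Z$, consider
$$M=\operatorname{End}^0W_1\otimes\operatorname{End}^0W_2,$$
where $\operatorname{End}^0$ denotes the traceless part. Its direct image is a summand of $\operatorname{End}V$. A compact element interchanging the two factors has trace at most $w^2$ in absolute value on $M$. By Lemma 5.3, or directly if $Z'=Z$, we have $\chi(M)\ge-O(w^2)$ on $Z'$.

On $Z'$, the $W_i$ define irreducible local systems. Put $U=W_1\otimes W_2$. By Lemma 5.1,
$$\operatorname{dr}\operatorname{End}U=\operatorname{dr}M+\sum_{i=1,2}\operatorname{dr}\operatorname{End}W_i\le\operatorname{dr}M+2w^{-2}\operatorname{dr}\operatorname{End}U.$$
Hence $\Sigma(U)\le\chi_{Z'}+O(w^{-2})$. By Proposition 5.2, $W_2$ is non-hyperbolic. This is impossible, because the closure of its projective monodromy contains $S$, acting irreducibly in dimension $w\to\infty$.

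### Case 2: $w$ is bounded and $\ell\to\infty$

For $g\in G$, let $b(g)$ be the number of simple factors not centralized by $g$. Let $b'(g)$ be the number that it moves. A cycle of length $j\ge2$ on the factors contributes a factor at most $w^{2-2j}$ to $\phi$. So $\phi(t)\le2^{-b'(t)}$ for compact $t$.

If $b'(g)>0$, then (10) gives $\kappa(g)\le5/8$. If $b'(g)=0$ and $g\ne1$, then $\kappa(g)\le1-1/w$. Thus $\kappa$ is bounded away from $1$ on $G\setminus\{1\}$, and $s$ is bounded.

Pass to a subsequence on which, for each $\gamma\in\Gamma$, the number $b(\gamma)$ is bounded or tends to infinity. The elements for which it is bounded form a normal subgroup $K$.

If $K$ had finite index, it would be finitely generated, so it would centralize some simple factor. By normality it would centralize all of them, and so map trivially to $G$. Then $|G|$ would be bounded, which is false.

Consider the degree $\ell$ cover defined by the action on the factors. On it, $h^1(\operatorname{End}^0W_1)\le A$. By (1), $W_1$ has boundedly many non-scalar local monodromies. Hence, for fixed $j\ne0$,
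$$b(g_i^j)=b'(g_i^j)+O(1).$$

Let $e_i$ be as in Lemma 6.2. Suppose $e_i=\infty$. Then $b'(g_i^j)\to\infty$ for each $j\ne0$. By subadditivity of $b'$, for any fixed $D$, the gaps between the integers $j$ with $b'(g_i^j)\le D$ tend to infinity. So (10) gives $\kappa(g_i)\to0$.

Suppose $e_i<\infty$. Then $b'(g_i^j)\to\infty$ uniformly for $e_i\nmid j$, since all powers of $g_i^{e_i}$ move only the boundedly many factors that it moves. So (10) gives $\kappa(g_i)=\kappa(g_i^{e_i})/e_i+o(1)$.

Lemma 6.2 now shows that $V$ is elliptic. This is impossible, because $G$ is not solvable.

### A criterion for finite groups

**Lemma 6.3.** *Let $G$ be finite. Then $V$ is elliptic if the following two conditions hold.*

(i) *$\phi$ is bounded away from $1$ on $G\setminus\{1\}$.*

(ii) *Whenever $\phi(g)$ is bounded away from $0$, we have $|N:C_N(g)|=|N|^{o(1)}$.*

*Proof.* The number $\kappa(g)$ is the mean of $\phi$ over $\langle g\rangle$. So (i) bounds $s$. We may assume that $\phi$ converges pointwise on $\Gamma$ to a class function $\phi_\infty$. Let $K$ be the normal subgroup generated by the elements with $\phi_\infty\ne0$.

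Suppose $K$ has finite index. Then finitely many of these elements generate it. By (ii), the centralizer of $K$ in $N$ is nontrivial. It is normal in $G$, so it equals $N$.

A nontrivial element $g$ centralizing $N$ has $\phi(g)=0$: by Schur's lemma, some element of $N$ conjugates $\tilde g$ to a different scalar multiple of itself. The chosen generators of $K$ are therefore trivial in $G$. So $|G|$ is bounded, a contradiction.

Thus $K$ has infinite index. Define $e_i$ as in Lemma 6.2. The eigenvalue distribution of $\operatorname{Ad}g_i$ on the unit circle has Fourier coefficients $\phi(g_i^j)$, and has mass $\kappa(g_i)$ at $1$. Its weak limit $\omega_i$ has Fourier coefficients $\phi_\infty(\gamma_i^j)$. So $\omega_i$ is invariant under $\mu_{e_i}$, and is Haar measure if $e_i=\infty$. Hence
$$\limsup\kappa(g_i)\le\omega_i(\{1\})\le1/e_i.$$
For finite $e_i$, equality forces $\omega_i$ to be supported on $\mu_{e_i}$. Then $\phi(g_i^{e_i})\to1$, so $g_i^{e_i}=1$ by (i). Apply Lemma 6.2. ∎

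To check (i) and (ii), we use the following inequality, valid for any subgroup $H$ of the finite group $G$:
$$\phi(g)\le\frac1{|H|}\sum_{h\in H}\phi(g^{-1}hgh^{-1})^{1/2}.\tag{11}$$
To prove it, let $P$ be the mean of $\tilde h\tilde g\tilde h^{-1}$ over $H$, and expand $|\operatorname{tr}P|^2\le n\operatorname{tr}(P^*P)$.

### Case 3: $N$ is abelian or a finite simple group of Lie type

Let $N$ be abelian. Its nontrivial elements have trace zero, as above, so lifts of its elements form a basis of $\operatorname{End}V$. The group $G$ permutes the corresponding lines. Hence $\phi(g)\le|N:C_N(g)|^{-1}$. Also $\phi(g)=0$ if $g\ne1$ centralizes $N$. Both conditions of Lemma 6.3 hold, and $V$ is elliptic.

Let $N=S$ be of Lie type over $\mathbb F_q$. Apply (11) with $H=S$. For $g\ne1$, at least half of the commutators are nontrivial, so (F1) gives (i).

For fixed $\epsilon>0$, let $S_\epsilon$ be the set of $h\in S$ with $\phi(h)^{1/2}\ge\epsilon$. If $q\to\infty$, then $S_\epsilon=\{1\}$. If $q$ is bounded, $S$ is classical with natural module of dimension $D\to\infty$. The elements of $S_\epsilon$ then have bounded support, so $|S_\epsilon|\le q^{O(D)}=|S|^{o(1)}$. By (11),
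$$\phi(g)\le\epsilon+\frac{|S_\epsilon|}{|S:C_S(g)|},$$
which gives (ii). So $V$ is elliptic, which is impossible for nonsolvable $G$.

### Case 4: $N=A_m$ with $m\to\infty$

Here $G\subset S_m$. Either $V|_{A_m}$ is a spin representation, or it is a constituent of some $S^\lambda$. We may assume $\lambda_1\ge\lambda_1'$.

*Suppose first that $V$ is spin, or that $\lambda_1\le2m/3$.* There is a fixed $\beta<1$ such that $\phi(h)^{1/2}\le\beta^j$ for every involution $h\in A_m$ moving $j$ points. For $S^\lambda$ this follows from (F2), since classes of involutions do not split in $A_m$. In the spin case $\phi(h)=0$, because a lift of $h=(12)(34)\cdots$ anticommutes with a lift of $(13)(24)$.

Let $g$ move $j$ points. There is a set of at least $j/3$ points disjoint from its image under $g$. Let $H$ be generated by $b=\lfloor j/12\rfloor$ disjoint double transpositions in that set. Then (11) gives
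$$\phi(g)\le\Bigl(\frac{1+\beta^8}2\Bigr)^b.$$
This proves (ii), because an element moving boundedly many points has centralizer of index $m^{O(1)}$. It also proves (i) for $j\ge12$.

If $0<j<12$, a double transposition is a product of boundedly many conjugates of $g^{\pm1}$. The function $\sqrt{1-\phi(g)}$ is subadditive, being proportional to the Hilbert–Schmidt norm of $\operatorname{Ad}g-1$. So (i) holds here too, and Lemma 6.3 gives a contradiction.

*Hence $\lambda_1>2m/3$.* Then $S^\lambda$ is irreducible on $A_m$, and $\operatorname{End}V=S^\lambda\otimes S^\lambda$. Also $\lambda\ne(m)$ and $\lambda_1-\lambda_2\ge2$. Put $W=S^{(m-1,1)}$.

By (F3), if $S^\nu\subset S^\mu\otimes S^\mu$, this remains true after inserting a column into $\mu$ and adding the same number of boxes to the first row of $\nu$. The same holds for inserting a row into $\mu$, since transposing $\mu$ does not change the tensor square.

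The diagram $\lambda$ arises from $(3,1)$ by such insertions. The square of $S^{(3,1)}$ has constituents $(4),(3,1),(2,2),(2,1,1)$. So $\operatorname{End}V$ contains all four constituents of $\operatorname{End}W$. By Proposition 4.3, $W$ is standard.

Suppose $\lambda\ne(m-1,1)$. Then $\lambda$ also arises by insertions from $(2,2)$ or $(3,1,1)$. Their squares contain $(1^4)$ and $(2,1^3)$ respectively. So $\operatorname{End}V$ contains $S^{(m-3,1^3)}=\bigwedge^3W$.

An operator with simple spectrum on $W$ has at most $\frac13\binom{m-1}2$ independent fixed vectors in $\bigwedge^3W$. For a transposition $g$, the rank of $g-1$ on $\bigwedge^3W$ is $\binom{m-2}2$. By (1),
$$a(V)\ge\binom{m-2}2-\frac23\binom{m-1}2\to\infty,$$
a contradiction. Thus $V$ is standard.

### Case 5: $N=S$ is a fixed simple algebraic group

Write $V=V_\lambda$. Some coordinate of the highest weight $\lambda$ tends to infinity. Let $\omega$ be the sum of the fundamental weights in the $G$-orbit of that node. Weyl's dimension formula gives $\dim V_{\lambda+j\omega}=(1+o(1))n$ for fixed $j$.

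Realize these modules as spaces of sections of line bundles on the flag variety. Fix $D$, and let $g\in G$ have order at least $D$. Let $F\subset V$ be an eigenspace of a lift of $g$. Ratios of elements of $F$ are $g$-invariant rational functions.

The group $G$ acts faithfully on the partial flag variety defined by $\omega$. So for generic $v_1,v_2\in V_\omega$, the function $v_2/v_1$ has at least $D$ distinct translates under powers of $g$. Its powers with exponents $0,\dots,D-1$ are therefore linearly independent over the field of $g$-invariant functions.

It follows that the subspaces $v_1^{D-1-j}v_2^jF$, for $0\le j<D$, are independent in $V_{\lambda+(D-1)\omega}$. So $\dim F/n\le1/D+o(1)$.

Hence $\kappa(g)\le1/\operatorname{ord}g+o(1)$ uniformly in $g$. By Lemma 2.2, $V$ is non-hyperbolic, which is impossible.

### Case 6: $N=S$ is a classical algebraic group of growing rank

Let $W$ be the natural module, of dimension $m\to\infty$. Suppose that $V=V_\lambda$ is neither $W$ nor $W^*$. We derive a contradiction.

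*Step 1: a summand of degree four.* We claim that $\operatorname{End}V$ has a $G$-stable summand $M$ from the following table, where $\mathbb S_{22}$ is a Schur functor.

| Type | First possibility | Second possibility |
|---|---|---|
| linear | $\operatorname{End}S^2W-\operatorname{End}W$ | $\operatorname{End}\bigwedge^2W-\operatorname{End}W$ |
| orthogonal | $\mathbb S_{22}W-S^2W$ | $\bigwedge^4W$ |
| symplectic | $S^4W$ | $\mathbb S_{22}W-\bigwedge^2W$ |

Let $\theta$ be the highest root of $\mathfrak s=\operatorname{Lie}S$. If $\langle\lambda,\theta^\vee\rangle\ge2$, the square of the highest root vector acts nontrivially on $V$. The $G$-equivariant map $S^2\mathfrak s\to\operatorname{End}V$ then embeds $V_{2\theta}$, which is the first possibility.

Otherwise $V$ is an exterior power for $SL_m$, a spin or half-spin module, or a fundamental module for $Sp_m$. By (F4), $\operatorname{End}V$ contains the module of highest weight
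$$\epsilon_1+\epsilon_2-\epsilon_{m-1}-\epsilon_m,\qquad\epsilon_1+\epsilon_2+\epsilon_3+\epsilon_4,\qquad\text{or}\qquad2\epsilon_1+2\epsilon_2,$$
respectively. This is the second possibility. It is $G$-stable, because $\operatorname{End}V$ is multiplicity free in the linear case, and $G=S$ in the other two cases.

*Step 2: graph automorphisms.* In the linear case $G$ may contain outer elements. They interchange the two factors of $F\otimes F^*$, for $F=S^2W$ or $\bigwedge^2W$. So $\tau_M=O(m^{-2})$ on compact outer elements, and we pass to the double cover using Lemma 5.3.

In every case we now have a curve $Z$ on which $W$ is an irreducible local system, and
$$\operatorname{dr}M/\operatorname{rk}M\le\chi_Z+O(m^{-2}).\tag{12}$$

*Step 3: the character of $M$.* Lift a compact element to a unitary $t$ on $W$, preserving the bilinear form if there is one. Put $x_j=\operatorname{tr}(t^j)/m$. Choose the lift so that $x_1\ge0$, and put $y=x_1^2=\tau_{\operatorname{End}W}(t)$.

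On the unit circle, $z^j-1=j(z-1)+O(1-\operatorname{Re}z)$ for $j\le4$. Averaging over the eigenvalues gives $x_j=1+O(1-y)$.

The trace on $M$ is a fixed polynomial of degree four in the $mx_j$ and $m\bar x_j$. Its quartic part is a positive multiple of $m^4y^2$. Its cubic part is $m^3y$ times a linear form in $x_2,\bar x_2$. Subtracting $y^2$ times the value at the identity, term by term, gives
$$\tau_M=y^2+O(m^{-1})\,y(1-y)+O(m^{-2})(1-y).$$
Consequently
$$1-\operatorname{Re}\tau_M\ge\bigl(1-O(m^{-2})\bigr)(1-y)+\tfrac12(y-y^2).$$

Integrate against $\sum_x\nu_{g_x}$. By (10) and (12),
$$\chi_Z+O(m^{-2})\ge\bigl(1-O(m^{-2})\bigr)\Sigma(W)+\tfrac12\bigl(\Sigma(W\otimes W)-\Sigma(W)\bigr).$$
We also know that $\Sigma(W\otimes W)\ge\Sigma(W)\ge\chi_Z-2/m^2$. It follows that $\Sigma(W\otimes W)\le\chi_Z+O(m^{-2})$. By Proposition 5.2, $W$ is non-hyperbolic, a contradiction.

So $V$ is classical. This completes the proof of Proposition 6.1. ∎

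## 7. Proofs of the main results

### Proof of Theorem B

Let $V$ be primitive, with $a(V)\le A$ and $n\to\infty$. By Clifford theory, $V$ is isotypic under the preimage of a minimal normal subgroup of $G$. So $V$ is the tensor product of a basic system and a system of smaller rank.

Every tensor factor $U$ of $V$ is primitive. It satisfies $a(U)\le A$, because $\operatorname{End}U$ is a summand of $\operatorname{End}V$. By induction, $V$ is a tensor product of basic systems. Let $V_1$ be one of largest rank.

*Claim: if $V=U\otimes U'$ with $U'$ elliptic of rank $n'\ge3$, then $V$ is elliptic.*

By primitivity, $U'|_\Lambda$ is irreducible. So $\pi^*\operatorname{End}U'$ is a sum of $n'^2$ distinct characters of $\Lambda$. At most six characters have nontrivial stabilizer in $\mu_e$. Hence $\operatorname{End}U'$ has at least $(n'^2-6)/6\ge n'/6$ summands of the form $\pi_*\psi$.

Suppose $\pi^*U$ has a non-scalar local monodromy. For each such $\psi$, (1) on $E$ gives
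$$h^1(\pi_*\psi\otimes\operatorname{End}U)\ge\operatorname{dr}(\pi^*\operatorname{End}U)\ge\operatorname{rk}U.$$
Then $a(V)\ge n/6$, a contradiction. So $\pi^*V$ has scalar local monodromies, proving the claim.

If $n/\operatorname{rk}V_1\to\infty$, group the basic factors as $V=U\otimes V_2$ with $\operatorname{rk}U\ge\operatorname{rk}V_2\to\infty$. By Proposition 5.2, $V_2$ is non-hyperbolic. Its rank is large, so it is elliptic, and the claim applies.

Otherwise $V=V_1\otimes V_2$ with $\operatorname{rk}V_2$ bounded. Again $V_2$ is non-hyperbolic. By the claim, we may assume that it is not elliptic of rank at least $3$. A primitive elliptic system of rank two has finite projective monodromy by Proposition 3.2. Since $V_2$ is primitive, its projective monodromy is therefore $1$, $A_4$, $S_4$ or $A_5$. Its rank is then at most $6$.

Apply Proposition 6.1 to $V_1$. If $V_1$ is classical, we are done. If it is elliptic, use the claim. If it is standard, then two points have $\kappa_x(V)=o(1)$. Were $V_2$ of rank at least two, it would be non-scalar at some third point, giving $\Sigma(V)\ge2+\frac16-o(1)$. This contradicts (2). So $V$ is standard. ∎

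### Proof of Theorems C and A

Write $V=f_*L$, with $L$ primitive of rank $r$ on a curve $X$. Since $f_*\operatorname{End}L$ is a summand of $\operatorname{End}V$, we have $a(L)\le A$. If $r$ is bounded, apply Proposition 4.2.

Let $r\to\infty$. If $X$ has positive genus, (2) forces it to have genus one and forces all local monodromies of $L$ to be scalar. The projective monodromy is then abelian. The preimage of a nontrivial cyclic subgroup is abelian, normal and non-scalar, contradicting primitivity.

So $X=\mathbb P^1$, and Theorem B applies to $L$. If $L$ is standard or elliptic, then $V$ belongs to I or III, by Proposition 4.4 when $\deg f\ge2$. Otherwise $V=f_*(V_1\otimes V_2)$ with $\operatorname{rk}V_1\ge r/6\to\infty$. This proves Theorem C.

In the last case the monodromy is not virtually solvable. This proves Theorem A. ∎

### Proof of Corollary D

Each non-scalar local monodromy contributes at least $1/n$ to (2). So their number is bounded when $n$ is bounded. By Jordan's theorem, primitive finite subgroups of $PGL_n$ have bounded order for bounded $n$, and so fall into finitely many conjugacy classes. Part 1 now follows from Theorem B. Parts 2 and 3 follow from Theorem A and Proposition 3.2.

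For part 4, let $n>n_0$ and consider the three families.

In family I, some local monodromy has $n$ distinct eigenvalues, so $n\le M$.

In family II, $Q\le2$ shows that $1$ is an eigenvalue at every non-cusp after normalization. The normalizing twist therefore takes values in $\mu_M$. Summing (5) over $\lambda\in\mu_M$, with $k\le2$, gives $n\le M$.

In family III, every element of $C_x$ is an eigenvalue of $g_x$, so $e$ divides $M$. Choose an eigenvalue $\lambda_x$ of each $g_x$. The scalar local monodromies of $\pi^*V$ have product $(\prod_x\lambda_x)^e$. Up to inversion, this is the commutator of lifts of two generators of $\Lambda$. Its order is thus the dimension of an irreducible summand $\Theta$ of $V|_\Lambda$. Hence $\dim\Theta\le M/e$, and $n\le e\dim\Theta\le M$. ∎
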